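\documentclass[11pt,letterpaper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Cee}{\mathbb{C}}
\newcommand{\Que}{\mathbb{Q}}
\newcommand{\Pee}{\mathbb{P}}
\newcommand{\Fee}{\mathbb{F}}
\newcommand{\Kee}{\mathbb{K}}
\newcommand{\Lee}{\mathbb{L}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\trdeg}{{\rm trdeg}\,}
\newcommand{\wpd}{\widetilde{\partial}}

\begin{document}
\title{On Elliptic Calabi--Yau Fourfolds with Many Complex Structure Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every elliptic Calabi--Yau fourfold, with or without a section, satisfies $h^{3,1}\leq 303148$. The bound is attained, and it answers a question raised by Taylor and Wang in connection with four-dimensional F-theory. We also describe the fourfolds near the bound. If $h^{3,1}\geq 275000$, then the Jacobian fibration of almost every small deformation is birationally fibered, over a Hirzebruch surface, by elliptic K3 surfaces with a singular fiber of type ${\rm II}^*$.
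\end{abstract}

\section{Introduction}

An {\bf elliptic Calabi--Yau fourfold} is a smooth, simply connected, complex projective fourfold $X$, with trivial canonical bundle and $H^2(X,\mathcal O_X)=0$, which has a morphism onto a normal threefold whose general fiber is a curve of genus one. We do not require a section. The deformation space of $X$ is smooth of dimension $h^{3,1}(X)$, and all small deformations of $X$ are again elliptic \cite{kollar}.

The analogous objects in dimension two, the elliptic K3 surfaces with section, depend on eighteen parameters. In dimension three, Taylor \cite{taylor} used the minimal model theory of the base surface to show that there are at most $491$ parameters. In dimension four the largest known value, found in \cite{cpr} and \cite{klry}, is $h^{3,1}=303148$. It belongs to a crepant resolution of the general hypersurface
\begin{equation}\label{max}
X_{3612}\ \subset\ \Pee(1,1,84,516,1204,1806).
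\end{equation}
Taylor and Wang \cite[Section 3.2]{tw} asked whether this is the maximum, and gave computational evidence for bases which are toric surface bundles over $\Pee^1$. Boundedness theorems for elliptic Calabi--Yau varieties have since been proved in \cite{bds}, \cite{efgms} and \cite{fx}, and bounds for the Betti numbers of Calabi--Yau fourfolds have been announced in \cite{xu}. To our knowledge, none of these gives a numerical bound for $h^{3,1}$. The goal of this paper is to find the exact one.

\begin{theorem}\label{main}
Every elliptic Calabi--Yau fourfold $X$ satisfies $h^{3,1}(X)\leq 303148$. This bound is attained.
\end{theorem}

\noindent The proof also explains the number. Let $S$ be a smooth projective surface, and choose sections $t_w\in H^0(S,-wK_S)$ for
$$ w\in\mathcal W=\{4,10,12,16,18,22,24,28,30,36,42\}. $$
These define a fourfold fibered over $S$:
\begin{equation}\label{normal}
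\begin{split}
y^2\ =\ x^3&+(t_4z^4+t_{10}z^3+t_{16}z^2+t_{22}z+t_{28})\,x\\
&+z^7+t_{12}z^5+t_{18}z^4+t_{24}z^3+t_{30}z^2+t_{36}z+t_{42}.
\end{split}
\end{equation}
The equation is Brieskorn's normal form for elliptic K3 surfaces with a fiber of type ${\rm II}^*$ (see \cite{hu}). Fibrations of this kind are studied by Alexeev in \cite{alexeev}.

\begin{theorem}\label{structure}
Let $X$ be an elliptic Calabi--Yau fourfold with $h^{3,1}(X)\geq 275000$. For almost every small deformation of $X$, the Jacobian of its genus one fibration is birational to a fourfold $(\ref{normal})$ over a Hirzebruch surface $\Fee_n$, where
$$ 76\leq n\leq 84 \qquad \text{and} \qquad h^{3,1}(X)\ \leq\ 303148-3441\,(84-n). $$
If $h^{3,1}(X)=303148$, this Jacobian is birational to a hypersurface $(\ref{max})$.
\end{theorem}

\noindent Mori theory divides the problem into three cases, in which the base is a Fano threefold, a del Pezzo fibration or a conic bundle. This division was suggested in \cite{tw}, and it is used in \cite{gmpsw} to bound Mordell--Weil ranks. The difficulty is that the base is singular and has moduli of its own, so that counting Weierstrass coefficients is not enough. We bound instead the transcendence degree of a field of definition, by differentiating the Weierstrass equation along derivations of the field $\Cee$. This counts the moduli of the base and of the fibration at once.

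Let us also describe the string theory motivation. In eight dimensions, F-theory on an elliptic K3 surface is dual to the heterotic string on a torus. Clingher and Doran \cite{cd} described explicitly a region of the K3 moduli space on which this duality holds. Four-dimensional vacua come from elliptic Calabi--Yau fourfolds, and the duality can be applied fiberwise when the fourfold is fibered by elliptic K3 surfaces. By Theorem \ref{structure}, a large number of moduli forces such a fibration, birationally, and forces the ADE type of its fibers to contain $E_8$. Theorem \ref{main} establishes one of the geometric assumptions behind the proposal in \cite{tw} that the fourfold $(\ref{max})$ carries most of the flux vacua of F-theory.

The paper is organized as follows. Section \ref{prelim} reduces the problem to one about fields of definition. Section \ref{rev} collects the invariant theory of elliptic K3 surfaces that we need. The main estimate is stated in section \ref{bound} and proved in section \ref{proof}. In section \ref{conseq} we deduce Theorems \ref{main} and \ref{structure}.

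\section{Preliminaries}\label{prelim}

We use the terminology and the standard theorems of \cite{km}. Transcendence degrees of subfields of $\Cee$ are taken over $\Que$.

Let $\Kee$ be the function field of a complex threefold and let $\eta$ be a non-zero rational three-form. Consider rational pluri-anticanonical forms
$$ f=f_0\,\eta^{-4},\qquad g=g_0\,\eta^{-6},\qquad 4f^3+27g^2\neq 0. $$
They determine a fourfold $W$ with equation $y^2=x^3+f_0x+g_0$, together with a four-form $\Omega_W=(dx/y)\wedge\eta$. Up to birational equivalence, $(W,\Omega_W)$ does not depend on $\eta$.

\begin{dfn}
The triple $(\Kee,f,g)$ is a {\bf Weierstrass datum} if:
\begin{itemize}
\item[(W1)] the measure $(|f|^{1/2}+|g|^{1/3})^{-1}$ has finite total mass,
\item[(W2)] $\Kee$ has a normal, projective, rationally connected model $B$ such that $f\in H^0(B,-4K_B)$ and $g\in H^0(B,-6K_B)$.
\end{itemize}
A model as in {\rm (W2)} is called {\bf admissible}.
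\end{dfn}

\noindent For a prime divisor $E$ on any normal model of $\Kee$, put
$$ \delta(E)=\min\left(\tfrac14\ord_Ef,\ \tfrac16\ord_Eg\right), $$
the orders being those of pluri-anticanonical forms on that model. Condition (W1) gives $\delta(E)<1$, and hence $\delta(E)\leq 5/6$. On an admissible model, let $\Delta$ be $1/12$ times the divisor of a general linear combination of $f^3$ and $g^2$. Then $K_B+\Delta\sim_{\Que}0$. On a log resolution of the pencil, the crepant pull-back of $\Delta$ is $\sum\delta(E)E+\frac1{12}M$, with $M$ general in a free linear system. Therefore $(B,\Delta)$ is klt, and the coefficients of $\Delta$ are at most $5/6$.

\begin{prop}\label{jacobian}
Let $X\to B$ be an elliptic Calabi--Yau fourfold with holomorphic volume form $\Omega$. Its Jacobian fibration is given by a Weierstrass datum, and there is a generically finite dominant map $X\dashrightarrow W$ pulling $\Omega_W$ back to a non-zero integer multiple of $\Omega$.
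\end{prop}
\begin{proof}
Write $\Omega=\alpha\wedge\eta$, with $\alpha$ a regular differential on the generic fiber. The Jacobian of that fiber has a unique equation $y^2=x^3+f_0x+g_0$ in which $\alpha$ corresponds to $dx/y$. A divisor $D$ of degree $m>0$ on the generic fiber gives the required map, $P\mapsto mP-D$. The base $B$ is rationally connected by \cite[Theorem 14]{kl}.

The classical estimate for the area of a period lattice shows that the push-forward of $|\Omega|^2$ lies between constant multiples of
$$ (|f|^{1/2}+|g|^{1/3})^{-1}\qquad\text{and}\qquad \log(2+|j|)\,(|f|^{1/2}+|g|^{1/3})^{-1}, $$
where $j$ is the $j$-invariant. The lower estimate gives (W1).

Let $E\subset B$ be a prime divisor, and take the tube of radius $\varepsilon$ around a small general piece of $E$. By the upper estimate, its mass is $O(\varepsilon^{2-2\delta(E)}|\log\varepsilon|)$. Its preimage contains a tube of comparable radius around a piece of a divisor of $X$. Since $\Omega$ has no zeros, the mass is at least a constant times $\varepsilon^2$. Hence $\delta(E)\geq0$, which is (W2).
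\end{proof}

\begin{dfn}
The {\bf number of parameters} $\nu$ of a Weierstrass datum is the least transcendence degree of an algebraically closed field $k\subset\Cee$ with the following property: $(\Kee,f,g)$ is the pull-back, under a finite extension $\Kee'\subset\Kee$, of a triple $(\Kee',f',g')$ defined over $k$.
\end{dfn}

\noindent The triple $(\Kee',f',g')$ is not required to satisfy (W2).

\begin{prop}\label{periods}
Let $X$ be an elliptic Calabi--Yau fourfold. For almost every pair $(X_t,\Omega_t)$, consisting of a small deformation of $X$ and a volume form on it, the Weierstrass datum of any genus one fibration on $X_t$ satisfies $\nu\geq h^{3,1}(X)+1$.
\end{prop}
\begin{proof}
Put $h=h^{3,1}(X)$. By the local Torelli theorem, the classes $[\Omega_t]$ form a submanifold of dimension $h+1$ in $H^4(X,\Cee)$. Suppose that $\nu\leq h$ for a given pair. By Proposition \ref{jacobian}, $X_t$ dominates a smooth projective fourfold $Y$, and $\Omega_t$ is the pull-back of a four-form $\Omega_Y$, where $(Y,\Omega_Y)$ is defined over a field of transcendence degree at most $h$. The form $\Omega_Y$ is square integrable, hence holomorphic. The periods of $\Omega_t$ are rational linear combinations of those of $\Omega_Y$.

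All such pairs $(Y,\Omega_Y)$ occur in countably many smooth projective families, defined over $\overline{\Que}$, with bases of dimension at most $h$. The classes $[\Omega_t]$ in question therefore lie in countably many holomorphic images of polydiscs of dimension at most $h$. They form a set of measure zero.
\end{proof}

\noindent A {\bf Mori model} of a datum is an admissible model which has $\Que$-factorial terminal singularities and is a Mori fiber space.

\begin{lem}\label{mori}
Let $B_0$ be an admissible model and $B_0\to Z$ a fibration whose general fiber is rationally connected of positive dimension. Then there is a Mori model $B\to Z'$ over $Z$. If the generic fiber of $B_0\to Z$ is a smooth Fano variety of Picard number one, then $B\to Z'$ has the same generic fiber.
\end{lem}
\begin{proof}
Let $B_1\to B_0$ be a relative minimal model of a resolution. It is an isomorphism over the smooth locus of $B_0$. Since $K_{B_1}$ is nef over $B_0$, the negativity lemma shows that $f$ and $g$ are regular on $B_1$. Now run the minimal model program over $Z$. It extracts no divisors, so $f$ and $g$ stay regular. None of its birational steps can change a generic fiber of Picard number one.
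\end{proof}

\noindent We close with two elementary counting devices.

\begin{lem}\label{der}
Let $k_0\subset k_1\subset\Cee$ be fields, and let $\kappa$ be a linear map defined on the complex vector space ${\rm Der}(\Cee/k_0)$. If every derivation in the kernel of $\kappa$ vanishes on $k_1$, then $\trdeg k_1\leq\trdeg k_0+{\rm rank}\,\kappa$.
\end{lem}
\begin{proof}
The derivations dual to a transcendence basis of $k_1$ over $k_0$ extend to $\Cee$. Their images under $\kappa$ are linearly independent.
\end{proof}

\begin{lem}\label{points}
Let $D=\sum a_iC_i\equiv-K_S$ on a smooth projective surface $S$, with the $C_i$ distinct irreducible curves and $0<a_i\leq1-\varepsilon$. The number of points, infinitely near ones included, at which the strict transform of $D$ has multiplicity at least $1$ is at most
$$ \frac1\varepsilon\left(K_S^2+\sum a_i^2\,(K_S\cdot C_i+2)\right). $$
\end{lem}
\begin{proof}
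Let $m_i$ and $m=\sum a_im_i$ be the multiplicities of $C_i$ and $D$ at such a point. Summing over these points, one has $\sum m_i(m_i-1)\leq C_i^2+K_S\cdot C_i+2$, and $\sum m_im_j\leq C_i\cdot C_j$ for $i\neq j$. Add these inequalities with weights $a_ia_j$. Each point contributes $m^2-\sum a_i^2m_i\geq m(m-1+\varepsilon)\geq\varepsilon$ to the left side.
\end{proof}

\section{Review of the Invariant Theory of Elliptic K3 Surfaces}\label{rev}

Weierstrass equations of elliptic K3 surfaces are vectors $\varphi=(f,g)$ in
$$ V\ =\ H^0(\Pee^1,T^{\otimes4})\ \oplus\ H^0(\Pee^1,T^{\otimes6}), $$
where $T$ is the tangent bundle. This space has the basis
$$ e_{w,j}=z^{w+j}\,\partial_z^{\,w},\qquad w\in\{4,6\},\quad |j|\leq w. $$
The group ${\rm PGL}_2$ acts on $V$, and its Lie algebra acts by
\begin{equation}\label{lie}
(z^{i+1}\partial_z)\cdot e_{w,j}\ =\ (j-iw)\,e_{w,j+i},\qquad i=-1,0,1.
\end{equation}
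We let $\zeta\in\Cee^*$ act by $(\zeta^4f,\zeta^6g)$. This grades the finitely generated ring $\mathcal I$ of ${\rm PGL}_2$-invariants by {\bf weight}. We use three standard facts.
\begin{itemize}
\item[(I1)] The vector $\varphi$ is stable if and only if there is no point at which $\ord f\geq4$ and $\ord g\geq6$ \cite{miranda}. A stable vector has finite stabilizer, and its orbit is a fiber of $V\to{\rm Spec}\,\mathcal I$.
\item[(I2)] Every compact subset of ${\rm Spec}\,\mathcal I$ is the image of a compact subset of $V$ \cite{schwarz}.
\item[(I3)] Suppose that $\varphi\in V(\Cee((t)))$ is stable and that its invariants lie in $\Cee[[t]]$. Then, for some $N$, a translate of $\varphi$ under ${\rm PGL}_2(\Cee((t^{1/N})))$ lies in $V(\Cee[[t^{1/N}]])$. This is semistable reduction, as in \cite[Lemma 5.3]{mumford}.
\end{itemize}

\begin{lem}\label{66}
If $\zeta\in\Cee^*$ fixes a point of ${\rm Spec}\,\mathcal I$ other than the vertex, then $\zeta$ has order at most $66$.
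\end{lem}
\begin{proof}
Take $\varphi$ in the closed orbit over that point. Then $\zeta\cdot\varphi=\gamma\varphi$ for some $\gamma\in{\rm PGL}_2$. Replacing $\gamma$ by its semisimple part, we may assume that $\gamma e_{w,j}=u^je_{w,j}$. Hence $u^j=\zeta^w$ whenever $e_{w,j}$ occurs in $\varphi$. Since $\varphi$ is semistable, either some $e_{w,0}$ occurs, or some $e_{w,j}$ and $e_{w',-j'}$ occur with $j,j'>0$. In the first case $\zeta^w=1$. In the second, the order of $\zeta$ divides $(wj'+w'j)/\gcd(j,j')$, which is at most $6(5+6)$.
\end{proof}

\noindent A {\bf ${\rm II}^*$ point} of a stable vector $\varphi$ is a point where $\ord f\geq4$ and $\ord g=5$. There are at most two of them.

If there is exactly one, there is a unique coordinate $z$ which places it at infinity and puts $\varphi$ in the form $(\ref{normal})$. The coefficient $t_w$ then has weight $w$. If there are two, then
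\begin{equation}\label{two}
\varphi\ =\ \alpha\, e_{4,0}+\beta_-e_{6,-1}+\beta_0\,e_{6,0}+\beta_+e_{6,1}
\end{equation}
in a suitable coordinate. The quantities $\alpha$, $\beta_0$ and $\beta_-\beta_+$, of weights $4$, $6$ and $12$, do not depend on that coordinate.

In both cases the invariants are weighted homogeneous polynomials in the quantities just listed. By the Hilbert--Mumford criterion, the invariants of positive weight have no common zero except the origin. These quantities are therefore integral over $\mathcal I$.

\section{A Bound on the Number of Parameters}\label{bound}

By Lemma \ref{mori}, every Weierstrass datum has a Mori model. It is a Fano threefold of Picard number one, a del Pezzo fibration over $\Pee^1$, or a conic bundle over a rational surface. In the last case, $W$ is fibered by elliptic K3 surfaces.

\begin{theorem}\label{mainth}
Let $(\Kee,f,g)$ be a Weierstrass datum.
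\begin{itemize}
\item[(a)] If some Mori model is a Fano threefold, then $\nu<275000$.
\item[(b)] If some Mori model is a del Pezzo fibration and none is a conic bundle, then $\nu<275000$.
\item[(c)] If some Mori model is a conic bundle, then either $\nu<275000$, or the datum is given by $(\ref{normal})$ over $S=\Pee^2$ or $S=\Fee_n$ with $n\leq84$, and
\begin{equation}\label{count}
\nu\ \leq\ \sum_{w\in\mathcal W}h^0(S,-wK_S)\ -\ \dim{\rm Aut}(S).
\end{equation}
\end{itemize}
\end{theorem}

\noindent The theorem does not assume that $W$ has a smooth Calabi--Yau model. Its proof occupies the next section.

\section{Proof of Theorem \ref{mainth}}\label{proof}

\subsection{Derivations and Jacobians}\label{jac}

Parts (a) and (b) rest on one construction, a variant of the classical description of deformations by adjoint forms. Let $B$ be a Mori model and put $H_1=-K_B$. If $B$ is a del Pezzo fibration, let $H_2$ be the class of a fiber. Let $\widehat B$ be the torus bundle over the smooth locus of $B$ whose homogeneous functions are the sections of the integral combinations of the $H_i$. Its dimension $N$ is $4$ or $5$.

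Let $T_i$ be local generators of the $H_i$, with $T_1=\eta^{-1}$. The expression
$$ \Theta\ =\ T_1\,\eta\wedge\bigwedge_i d\log T_i $$
defines a global, nowhere vanishing $N$-form on $\widehat B$. Choose algebraically independent homogeneous functions $x_1,\dots,x_N$. In the del Pezzo case we take the last two to be the homogeneous coordinates of $\Pee^1$. Write
$$ dx_1\wedge\dots\wedge dx_N\ =\ J\,\Theta. $$
Then $J$ is a section with divisor $R\sim K_B+\sum\deg x_i$. Every derivation $\partial$ of $\Cee$ extends uniquely to a derivation $\wpd$ of $\Cee(\widehat B)$ with $\wpd x_i=0$ for all $i$. By uniqueness, $\wpd$ commutes with the Euler vector fields, so it preserves degrees.

\begin{lem}\label{adjoint}
The number $\nu$ is at most the rank of the map $\partial\mapsto(\wpd f,\wpd g,\wpd J)$. Moreover, for every homogeneous regular function $u$,
$$ J\,\wpd u\ \in\ H^0(B,R+\deg u). $$
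\end{lem}
\begin{proof}
Let $P_u$ be the monic minimal polynomial of $u$ over $\Cee(x_1,\dots,x_N)$. Differentiating $P_u(u)=0$, one sees that $\wpd u=0$ if and only if $\partial$ vanishes on the field of definition of $P_u$. Let $k$ be the algebraic closure of the field of definition of $P_f$, $P_g$ and $P_J$. By Lemma \ref{der}, $\trdeg k$ is at most the rank in question.

The graded field $k(x_1,\dots,x_N,f,g,J)$ is algebraic over $k(x_1,\dots,x_N)$, hence linearly disjoint from $\Cee$ over $k$. It contains elements $T_i$ of degree $H_i$, because $\deg J=\sum\deg x_i-H_1$. It also carries the form $\Theta=J^{-1}dx_1\wedge\dots\wedge dx_N$. Contracting $\Theta/T_1$ with the Euler fields gives a three-form $\eta$ on its degree zero part, and our two pluri-anticanonical forms are $(f/T_1^4)\eta^{-4}$ and $(g/T_1^6)\eta^{-6}$. So the datum is pulled back from a triple defined over $k$.

Near any smooth point of $B$, \'etale coordinates provide a homogeneous extension $\partial_0$ of $\partial$ which preserves regular functions on $\widehat B$. Then
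\begin{equation}\label{xi}
\wpd\ =\ \partial_0-\xi,\qquad\text{where $\xi$ is the vector field with } \xi(x_i)=\partial_0x_i.
\end{equation}
By Cramer's rule, $J\xi$ is regular. This gives the second assertion.
\end{proof}

\subsection{Proof of (a)}

Let $B$ be a Fano Mori model. Put $v=(-K_B)^3$, $P_m=h^0(-mK_B)$ and $q(m)=m(m+1)(2m+1)/12$. We use the following results.
\begin{itemize}
\item[(F1)] One has $v\leq64$ (see \cite{prokhorov}, and \cite{namikawa} for the Gorenstein case) and $P_8\geq2$ \cite{cc}.
\item[(F2)] One has $v\,q(m)-2m+1\leq P_m\leq v\,q(m)+2m+1$. Indeed, in Reid's Riemann--Roch formula the correction term lies between $0$ and $m\sum r_i/8$, where the $r_i$ are the indices in the basket. The inequality $\sum(r_i-1/r_i)\leq24$ gives $\sum r_i\leq32$. See \cite[Section 2.2]{jz}.
\item[(F3)] If $-K_B-aD$ is $\Que$-effective, with $D$ integral and $h^0(D)\geq2$, then $a\leq7$ \cite[Section 4.2]{jz}. Hence $|-mK_B|$ is not composed with a pencil when $P_m>7m+1$.
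\item[(F4)] The system $|-mK_B|$ is birational for $m\geq39$ \cite{cj}. It is also birational for
$$ m\geq\max(m_0+m_1+6,\ 3m_0+3m_1), $$
provided that $P_{m_0}\geq2$, $m_1\geq m_0$, and $|-m_1K_B|$ is not composed with a pencil \cite[Theorem 5.11]{cj}.
\end{itemize}
Take $m_0$ and $m_1$ as in (F4), and $m_2$ such that $|-m_2K_B|$ is birational. There are algebraically independent sections $x_1,\dots,x_4$ of degrees $m_0,m_0,m_1,m_2$. Then $R\sim-rK_B$ with $r=2m_0+m_1+m_2-1$, and Lemma \ref{adjoint} gives
\begin{equation}\label{fano}
\nu\ \leq\ P_{r+4}+P_{r+6}+P_{2r}\ \leq\ v\,\big(q(r+4)+q(r+6)+q(2r)\big)+8r+23.
\end{equation}
By (F2) and (F3), the requirements on $m_0$ and $m_1$ hold as soon as
$$ v(m_0+1)(2m_0+1)>24,\qquad v(m_1+1)(2m_1+1)>108. $$
The choice $(m_0,m_1,m_2)=(8,39,39)$ is always allowed. The following table lists a valid choice for each range of $v$, with the resulting bound $(\ref{fano})$.
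$$
\begin{array}{|c|ccc|c|c|}
\hline
v & m_0&m_1&m_2& r&\nu\leq\\
\hline
(0,1/6] & 8&39&39&93&234065\\
(1/6,2/5] & 8&18&39&72&263836\\
(2/5,5/7] & 5&11&39&59&262519\\
(5/7,1] & 4&8&36&51&240081\\
(1,2] & 3&7&30&42&273004\\
(2,5] & 2&5&21&29&235675\\
(5,30] & 1&3&12&16&271726\\
(30,64] & 1&1&8&10&172295\\
\hline
\end{array}
$$
This proves (a).

\subsection{Proof of (b)}

Among the Mori models which are del Pezzo fibrations, choose one, $B\to\Pee^1$, whose fibers have the largest degree $d$. Let $F$ be a general fiber and $Y$ the generic fiber. The latter is a smooth del Pezzo surface of Picard number one over $\Cee(s)$. In particular $d\neq7$, and $Y$ is geometrically $\Pee^1\times\Pee^1$ when $d=8$.

Let $\Sigma$ be the set of geometric points of $Y$ at which $f$ and $g$ have multiplicities at least $4$ and $6$. It is finite, because $\delta<1$. Outside $\Sigma$ the ideal $(f^3,g^2)$ has multiplicity at most $10$, so $(Y,\frac65\Delta)$ is log canonical there.

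\begin{claim}\label{rational}
If $d\geq4$, no point of $\Sigma$ is rational over $\Cee(s)$.
\end{claim}
\begin{proof}
Let $o\in\Sigma$ be rational. The sum of the Galois conjugates of a $(-1)$-curve is an integer multiple of $-K_Y$, so there are at least $d$ conjugates. For $d\geq4$, at most two $(-1)$-curves pass through a point. Hence $o$ lies on none of them, and the blow-up $Y'$ of $o$ is a del Pezzo surface of Picard number two. Its second extremal contraction is known \cite[Theorem 2.6]{iskovskikh}. For $d=4,9$ it is a conic bundle. For $d=5,6,8$ it is birational, onto a del Pezzo surface of degree $9,8,9$ respectively.

The exceptional divisor $E$ over $o$ has $\delta(E)\geq0$. By \cite[Corollary 1.4.3]{bchm} it can be extracted from $B$, which gives a $\Que$-factorial admissible model with generic fiber $Y'$. This model is of Fano type over $\Pee^1$. By \cite[Corollary 1.3.2]{bchm}, the second contraction of $Y'$ extends to a morphism after a birational contraction which leaves $Y'$ unchanged. Birational contractions preserve admissibility. Lemma \ref{mori} now produces a Mori model which is a conic bundle or a del Pezzo fibration of larger degree. Both are excluded.
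\end{proof}

\begin{claim}\label{gap}
The pair $(Y,\frac{210}{209}\Delta)$ is log canonical.
\end{claim}
\begin{proof}
We work over the algebraic closure of $\Cee(s)$. Write the log canonical threshold of the ideal $(f^3,g^2)$ as $1/(12\theta)$. Then $\theta<1$, and we must show that $1/(1-\theta)\leq210$. We may assume that $\theta>5/6$. The threshold is then computed by a divisor over a point $o\in\Sigma$. Let $r$ be the number of conjugates of $o$. By Claim \ref{rational}, either $d\leq3$ or $r\geq2$.

By Kawakita's theorem \cite{kawakita}, this divisor is obtained by a weighted blow-up in suitable coordinates $(u_1,u_2)$. Consider the Newton polygon generated by $\frac14$ times the exponents of $f$ and $\frac16$ times the exponents of $g$. Its boundary passes through $(\theta,\theta)$. No vertex has a coordinate strictly between $5/6$ and $1$. So $(\theta,\theta)$ is interior to a compact edge, whose endpoints have the form
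$$ P=\left(1-\frac pw,\ 1+\frac qw\right),\qquad P'=\left(1+\frac{q'}{w'},\ 1-\frac{p'}{w'}\right). $$
Here $w,w'\in\{4,6\}$, and $1\leq p\leq w$, $1\leq p'\leq w'$, $q,q'\geq0$ are integers. By symmetry we assume that $q\leq q'$.

Suppose first that $q=0$, and let $(1,\mu)$ be normal to the edge. Then
$$ \frac1{1-\theta}\ =\ \frac{w(1+\mu)}p\ \leq\ 6(1+\mu). $$
The order of $\Delta$ for the weights $(1,i)$ is the sum of the multiplicities of its strict transforms at the first $i$ infinitely near points along $u_2=0$. For $i\leq\mu$, this order is attained at a vertex whose second coordinate is at least $1$. Together with $o\in\Sigma$, this shows that each of the first $\lfloor\mu\rfloor$ multiplicities is at least $1$.

Apply Lemma \ref{points} with $\varepsilon=1/6$. Only curves of anticanonical degree one contribute positively to the sum there, and together they contribute at most $5d/6$. There are no such curves if $d\geq8$. Thus $r\lfloor\mu\rfloor\leq11d$, and $r\lfloor\mu\rfloor\leq6d$ if $d\geq8$. In all cases $\lfloor\mu\rfloor\leq33$, and so $6(1+\mu)<210$.

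Suppose now that $q\geq1$. One computes
$$ \frac1{1-\theta}\ =\ \frac{w(p'+q')+w'(p+q)}{pp'-qq'}\ \leq\ \frac{6(p+p'+q+q')}{pp'-qq'}. $$
The denominator is positive, so $q+q'\leq qq'+1\leq pp'$. The right side can exceed $210$ only if $pp'-qq'=1$ and $p+p'+q+q'\geq36$. This leaves
$$ (p,p',q,q')\ =\ (6,6,1,35),\quad(5,6,1,29),\quad(6,5,1,29), $$
with $w=w'=6$. After scaling, the initial form of $g$ is respectively
$$ u_2^7+u_1^{41},\qquad u_1(u_2^7+u_1^{34}),\qquad u_2(u_2^6+u_1^{35}). $$
These are isolated singularities, with Milnor numbers $240$, $211$ and $239$.

Let $C$ be the reduced curve $g=0$. It is defined over $\Cee(s)$, so $C\equiv-nK_Y$ with $n\leq6$, and it has at most $6d$ components. A Milnor number is at most twice the corresponding delta invariant. By the genus formula, the Milnor numbers of $C$ add up to at most $C^2+K_Y\cdot C+12d\leq42d$. So $211r\leq42d$. This fails both for $d\leq3$ and for $r\geq2$, $d\leq9$.
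\end{proof}

\noindent We now bound two thresholds on the threefold:
$$ a=\min\{t\geq0\ |\ -K_B+tF\text{ is nef}\},\qquad b=\sup\{t\ |\ -K_B-tF\text{ is $\Que$-effective}\}. $$
The canonical bundle formula \cite{ambro} has the following consequence, since its discriminant part is effective and its moduli part is nef.
\begin{itemize}
\item[$(*)$] If $G\geq0$, $G\sim_{\Que}-K_B-tF$, and $(Y,G)$ is klt, then $t\leq2$.
\end{itemize}
The next claim uses an interpolation argument of the kind found in \cite[Section 4.2]{jz}. The one after it is modeled on Viehweg's bootstrapping argument for positivity.

\begin{claim}\label{bclaim}
One has $b\leq212$ if $d\leq3$, and $b\leq26$ if $d\geq4$.
\end{claim}
\begin{proof}
Let $D\geq0$ with $D\sim_{\Que}-K_B-tF$, and put $G=(1-\tau)\Delta+\tau D$. By $(*)$, one has $\tau t\leq2$ whenever $(Y,G)$ is klt. By \cite[Theorem 1.7]{cheltsov}, the pair $(Y,\frac13D)$ is log canonical, and so is $(Y,\frac23D)$ if $d\leq3$.

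Let $d\leq3$. By Claim \ref{gap} and convexity, $(Y,G)$ is klt when $\frac{209}{210}(1-\tau)+\frac32\tau<1$, that is, when $\tau<1/106$.

Let $d\geq4$ and $\tau<1/13$. Then $\frac56(1-\tau)+3\tau<1$, so $(Y,G)$ is klt outside $\Sigma$. If it were not log canonical, the non-klt locus of $(Y,(1-\varepsilon)G)$ would be a non-empty subset of $\Sigma$ for small $\varepsilon>0$. By the connectedness theorem it would be a single geometric point, and hence a rational one. This contradicts Claim \ref{rational}. So $(Y,G)$ is log canonical for all $\tau<1/13$. It is then klt for all such $\tau$, because $(Y,\Delta)$ is klt.
\end{proof}

\begin{claim}\label{aclaim}
Put $\ell=420$ if $d\leq3$ and $\ell=211$ if $d\geq4$, and let $L=-K_B+\ell F$. Then $H^0(B,mL)\to H^0(F,-mK_F)$ is surjective for every $m\geq1$.
\end{claim}
\begin{proof}
Let $1\leq t<6/5$, and let $k>(m+1-t)a+1$ be an integer. The class
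$$ -mK_B+(k-1)F-(K_B+t\Delta)\ \equiv\ -(m+1-t)K_B+(k-1)F $$
is ample. By Nadel vanishing, every section of $-mK_F$ which lies in the multiplier ideal of $t\Delta|_F$ extends to a section of $-mK_B+kF$. Taking $t=1$, we see that it suffices to prove $a\leq\ell-2$.

We may assume that $a>20$. Take $t=11/10$, $m$ large, and $k$ as small as allowed. Then $k<ma$, so $-mK_B+kF$ is negative on some curve $\Gamma$. This curve is horizontal and lies in the base locus. By the extension property, $\Gamma$ is a component of the non-klt locus of $(B,\frac{11}{10}\Delta)$. It is thus one of the finitely many curves in the closure of $\Sigma$. Letting $m\to\infty$, we find such a curve with
$$ a\ \leq\ (K_B\cdot\Gamma)/(F\cdot\Gamma). $$
By Claim \ref{gap}, $\Gamma$ is a log canonical center of $(B,t'\Delta)$ for some $t'\geq210/209$. Subadjunction, which requires log canonicity only at the generic point of $\Gamma$ \cite[Theorem 1.2]{fh}, gives
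$$ (1-t')\,K_B\cdot\Gamma\ =\ (K_B+t'\Delta)\cdot\Gamma\ \geq\ -2. $$
Hence $K_B\cdot\Gamma\leq418$. Finally, $F\cdot\Gamma\geq2$ when $d\geq4$, by Claim \ref{rational}.
\end{proof}

\noindent We can now count parameters. Put $h_m=h^0(F,-mK_F)=dm(m+1)/2+1$. Let $D\sim_{\Que}kF$ be a vertical divisor, with $k\geq0$. Filtering sections by their order of vanishing along $F$ gives
\begin{equation}\label{sections}
h^0(B,-mK_B+D)\ \leq\ h_m\,(mb+k+1),\qquad m\geq0.
\end{equation}
Choose general sections $x_1,x_2,x_3,u$ of multiples of $L$, the multiples being
$$ (1,1,2,3)\ \text{ if } d=1,\qquad(1,1,1,2)\ \text{ if } d=2,\qquad(1,1,1,1)\ \text{ if } d\geq3. $$
Write $e+1$ for the sum of the first three multiples and $e'$ for the last. Apply section \ref{jac} to $x_1,x_2,x_3$ and the two coordinates of $\Pee^1$.

By Claim \ref{aclaim}, the four sections restrict to generators of the anticanonical ring of $F$ if $d\leq3$. If $d\geq4$, they define a general projection of $F$ to $\Pee^3$. In either case they give an immersion of the punctured cone over $F$ outside a set of codimension two. Also, the ramification curve $R|_F\in|-eK_F|$ is smooth.

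Write $R=R^h+R^v$ as the sum of its horizontal and vertical parts, with $R^v\sim_{\Que}\rho F$. Since $R\sim-eK_B+((e+1)\ell+2)F$, statement $(*)$ applied to $R^h/e$ gives
$$ \rho\ \leq\ (e+1)(\ell+2). $$
By Lemma \ref{adjoint} and $(\ref{sections})$, the map $\partial\mapsto\wpd u$ has rank at most
$$ A\ =\ h_{e+e'}\,\big((e+e')b+(e+e'+1)\ell+3\big). $$
Suppose that $\wpd u=0$. The vector field $\xi$ in $(\ref{xi})$ then takes regular values on $u$ as well as on the $x_i$. By the immersion property, $\xi$ has no horizontal poles. Its poles are therefore bounded by $R^v$, and
$$ \wpd f\in H^0(-4K_B+R^v),\qquad\wpd g\in H^0(-6K_B+R^v). $$
Since $\wpd$ annihilates $J\Theta$, the function $\wpd J/J$ differs from the divergence of $\xi$ by a regular function. So it lies in $H^0(B,2R^v)$. Lemma \ref{adjoint} and $(\ref{sections})$ now give
$$ \nu\ \leq\ A+h_4(4b+\rho+1)+h_6(6b+\rho+1)+2\rho+1. $$
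The resulting bounds are as follows, the last being computed at $d=9$.
$$
\begin{array}{|c|cc|ccc|c|}
\hline
d&e&e'&\ell&b\leq&\rho\leq&\nu\leq\\
\hline
1&3&3&420&212&1688&189156\\
2&2&2&420&212&1266&218096\\
3&2&1&420&212&1266&274655\\
\geq4&2&1&211&26&639&271098\\
\hline
\end{array}
$$
This proves (b).

\subsection{Proof of (c)}

Let $B\to S_0$ be a Mori model which is a conic bundle, and put $\Lee=\Cee(S_0)$. Choose a rational two-form $\eta$ on $S_0$ and a coordinate on the geometric generic fiber. Then $(f,g)$ becomes a vector $\varphi\in V(\overline{\Lee})$. It is stable by (I1), because $\delta<1$. For an invariant $I$ of weight $w$, the form $I(\varphi)\eta^{-w}$ does not depend on the choices. It is therefore defined over $\Lee$, and we denote it simply by $I(\varphi)$.

Outside a finite subset of $S_0$, the threefold $B$ is smooth and the fibers are reduced conics. Restrict $B$ to a general curve in this open set, and contract one line in each singular fiber. We obtain:
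\begin{itemize}
\item[$(**)$] Over such a curve there is a $\Pee^1$-bundle on which $f$ and $g$ are regular.
\end{itemize}
In particular, the forms $I(\varphi)$ are regular on $S_0$. For a prime divisor $D$ on any model of $\Lee$, let $\delta_S(D)$ be the minimum of $\ord_DI(\varphi)/w$ over the invariants of positive weight.

\begin{claim}\label{base}
The measure $\big(\sum|I(\varphi)|^{2/w}\big)^{-1}$, where $I$ runs over homogeneous generators of $\mathcal I$, has finite mass. Moreover, $\delta_S(D)\leq65/66$ for every $D$.
\end{claim}
\begin{proof}
By (I1) and (I2), the stable vectors with $\sum|I|^{2/w}=1$ have translates in a fixed compact set. For such vectors, the integral of $(|f|^{1/2}+|g|^{1/3})^{-1}$ over $\Pee^1$ is therefore bounded below by a positive constant. By homogeneity and Fubini's theorem, (W1) implies the first assertion. Hence $\delta_S(D)<1$.

Put $\delta=\delta_S(D)$, and let $t$ be a local equation of $D$. The residues of the $t^{-w\delta}I(\varphi)$ define a point of ${\rm Spec}\,\mathcal I$ other than the vertex. Such a residue vanishes unless $w\delta$ is an integer, so this point is fixed by $e^{2\pi i\delta}$. By Lemma \ref{66}, the denominator of $\delta$ is at most $66$.
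\end{proof}

\begin{claim}\label{surface}
The field $\Lee$ has a model $S=\Pee^2$ or $S=\Fee_n$, with $n\leq132$, on which all the $I(\varphi)$ are regular. In suitable coordinates, the curves of $S$ which are exceptional over $S_0$ are defined over an algebraically closed field $k_0$ with $\trdeg k_0\leq9240$.
\end{claim}
\begin{proof}
By a theorem of Mori and Prokhorov \cite[Theorem 1.2.7]{mp}, the surface $S_0$ has Du Val singularities. Its minimal model program ends with a Du Val surface $S_1$ which is either a del Pezzo surface or a fibration over $\Pee^1$ with rational fibers. The $I(\varphi)$ are regular on $S_1$. They are also regular on its minimal resolution $\widetilde S$, which is crepant, and on every smooth contraction $S$ of $\widetilde S$. The curves of $S$ which are exceptional over $S_0$ come from $(-2)$-curves of $\widetilde S$.

If $S_1$ is del Pezzo, then $\widetilde S$ is $\Fee_0$, $\Fee_2$, or a blow-up of $\Pee^2$ in at most eight points. We can then take $\trdeg k_0\leq16$.

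Otherwise, contract $(-1)$-curves in the fibers of $\widetilde S$ until $S=\Fee_n$ is reached. Every section of $-wK_S$ vanishes to order at least $w(1-2/n)$ along the negative section. So $n\leq132$, by Claim \ref{base}. The exceptional curves are fibers, each of which contains a point that is blown up in $\widetilde S$. At such a point, every $I(\varphi)$ of weight $w$ has multiplicity at least $w$. Take a general invariant of sufficiently divisible weight $w$, and apply Lemma \ref{points} to $\frac1w{\rm div}\,I(\varphi)$, with $\varepsilon=1/66$. Only the negative section contributes positively to the sum, and it contributes at most $n$. So there are at most $66(8+n)\leq9240$ exceptional fibers. Their positions generate the required field.
\end{proof}

\noindent We fix $S$ and $k_0$, and use only two-forms $\eta$ defined over $k_0$.

\begin{claim}\label{descent}
If all the $I(\varphi)$ are defined over an algebraically closed field $k$, then $\nu\leq\trdeg k$.
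\end{claim}
\begin{proof}
Choose $\varphi_1\in V(\overline{k(S)})$ with the same invariants as $\varphi$, and let $G$ be its finite stabilizer. The two components of $\varphi_1$ descend to rational tensors on $\Pee^1/G$. By (I1), every Galois conjugate of $\varphi_1$ is a translate of $\varphi_1$, by an element which is unique modulo $G$. So $\Pee^1/G$ and its two tensors descend to $k(S)$. For the same reason, the map from the generic fiber of $B$ to this curve is canonical, and hence defined over $\Lee$. The datum is the pull-back under this map.
\end{proof}

\noindent Let $S^\circ\subset S$ be a dense open set over which the conic bundle is smooth and $\varphi$ is stable. The spaces $V/\mathfrak{sl}_2\varphi$ form a vector bundle of rank $19$ over $S^\circ$. A derivation $\partial\in{\rm Der}(\Cee/k_0)$ acts on functions on $S$ through their coefficients, and hence on functions on \'etale covers. Choose a fiber coordinate \'etale locally. A change of this coordinate alters $\partial\varphi$ by an element of $\mathfrak{sl}_2\varphi$. So the class of $\partial\varphi$ is a well-defined section $\kappa(\partial)$ of the bundle.

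If $\kappa(\partial)=0$, then $\partial$ annihilates every $I(\varphi)$. By Lemma \ref{der} and Claim \ref{descent},
\begin{equation}\label{nukappa}
\nu\ \leq\ 9240+{\rm rank}\,\kappa.
\end{equation}

\begin{claim}\label{slopes}
If $\varphi$ has no ${\rm II}^*$ point, then ${\rm rank}\,\kappa\leq258457$.
\end{claim}
\begin{proof}
The image of $\kappa$ is finite dimensional, since all our objects are defined over a finitely generated field. It generates a torsion-free sheaf $\mathcal A$ on $S$, of rank at most $19$. Shrink $S^\circ$ so that $\mathcal A$ is a subbundle there and no fiber over $S^\circ$ has a ${\rm II}^*$ point.

Let $C\subset S$ be a general smooth rational curve, defined over $k_0$, of the following kind: a line on $\Pee^2$, a curve of type $(1,1)$ on $\Fee_0$, or a section with $C^2=n$ on $\Fee_n$ for $n\geq1$. Put $c=C^2$. Then $1\leq c\leq132$ and $-K_S\cdot C=c+2$. Write
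$$ \mathcal A|_C\ =\ \bigoplus_i\mathcal O\big((c+2)\alpha_i\big),\qquad\alpha_1\geq\alpha_2\geq\dots\geq0. $$
Filter sections by their order of vanishing along $C$. The elementary inequality $\sum_{j\geq0}(t-jc)_+\leq(t+c/2)^2/2c$, in which $t_+=\max(t,0)$, gives
\begin{equation}\label{square}
{\rm rank}\,\kappa\ \leq\ h^0(S,\mathcal A)\ \leq\ \frac{(c+2)^2}{2c}\sum_i\left(\alpha_i+\tfrac12\right)^2\ \leq\ \frac{134^2}{264}\sum_i\left(\alpha_i+\tfrac12\right)^2.
\end{equation}
It suffices to show that the last sum is at most $3800$.

Statement $(**)$ applies at every point of $C$ outside the exceptional curves of Claim \ref{surface}. The remaining points are defined over $k_0$, and (I3) applies to them. So there are a finite cover $C'\to C$, {\em defined over $k_0$}, and a $\Pee^1$-bundle $\pi\colon P\to C'$ on which $f$ and $g$ are regular. In other words, $\varphi$ is a section of
$$ \mathcal V\ =\ \pi_*T_{P/C'}^{\otimes4}(-4K_S)\ \oplus\ \pi_*T_{P/C'}^{\otimes6}(-6K_S). $$
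The bundle $\pi_*T_{P/C'}$ has rank $3$ and degree $0$, and its action on $\varphi$ injects it into $\mathcal V$. Let $\mathcal G$ be the saturation of its image, so that $\deg\mathcal G\geq0$.

Because $C'$ is defined over $k_0$, our derivations preserve its local rings. Computing in local trivializations of $P$, we see that each $\kappa(\partial)$ is an everywhere regular section of $\mathcal V/\mathcal G$. Hence the pull-back of $\mathcal A$ injects into $\mathcal V/\mathcal G$. Normalize degrees on $C'$ so that $-K_S$ has degree one. Taking preimages and saturating, we obtain for each $i$ a subbundle $\mathcal H_i\subset\mathcal V$ with
\begin{equation}\label{sub}
\mathcal G\subset\mathcal H_i,\qquad{\rm rank}\,\mathcal H_i=i+3,\qquad\alpha_1+\dots+\alpha_i\leq\deg\mathcal H_i.
\end{equation}

If $P$ is semistable, the two summands of $\mathcal V$ are semistable, of slopes $4$ and $6$. Then $\alpha_1+\dots+\alpha_i\leq6i+18$. By Karamata's inequality, the sum in $(\ref{square})$ is at most $24.5^2+18\cdot6.5^2<3800$.

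Otherwise $P$ has a section with normalized self-intersection $-\lambda<0$. Take it to be $z=0$. The order of vanishing along it filters $\mathcal V$, and the graded piece spanned by $e_{w,j}$ has degree $w+j\lambda$. Let $-m$ be the least $j$ which occurs in $\varphi$. Let $e_{w_0,-m}$ occur, with $w_0=4$ if possible. Stability gives $m\geq1$. If $m=1$ then $w_0=4$, since there is no ${\rm II}^*$ point. The coefficient of $e_{w_0,-m}$ is a non-zero section, so $w_0-m\lambda\geq0$. Therefore
$$ \lambda\leq4,\qquad\text{and}\qquad\lambda>3\ \text{ only if }\ (w_0,m)=(4,1). $$

Order the pairs $(w,j)$ by $j$, putting $w_0$ first when the values of $j$ agree. This refines the filtration to a full flag. Call $(w,j)$ a {\bf pivot} of a subbundle if it is the lowest index occurring in some rational section of that subbundle. The number of pivots equals the rank, and the degree of the subbundle is at most the sum of $w+j\lambda$ over its pivots. Let $U\geq0$ be this sum for $\mathcal G$.

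By $(\ref{lie})$, the pairs $(w_0,-m)$ and $(w_0,-m+1)$ are pivots of $\mathcal G$. If $m<w_0$, the third pivot is $(w_0,-m-1)$, and $U=3(w_0-m\lambda)$. If $m=w_0$, the third pivot has degree at most $6+6\lambda$, and $U\leq2w_0+6+(7-2w_0)\lambda$. Thus $U\leq18$ in every case, and $U=12-3\lambda$ when $\lambda>3$.

Let $\beta_1\geq\dots\geq\beta_{22}$ be the numbers $(w+j\lambda)_+$, so that $\beta_1=6+6\lambda$. The pivots of $\mathcal H_i$ include those of $\mathcal G$. By $(\ref{sub})$,
$$ \alpha_1+\dots+\alpha_i\ \leq\ U+\beta_1+\dots+\beta_i. $$
Karamata's inequality then yields
\begin{equation}\label{psi}
\sum_i\left(\alpha_i+\tfrac12\right)^2\ \leq\ \left(\beta_1+U+\tfrac12\right)^2+\sum_{i=2}^{22}\left(\beta_i+\tfrac12\right)^2\ =\ \Psi(\lambda)+U(U+12\lambda+13),
\end{equation}
where $\Psi(\lambda)=\sum_{w,j}\left((w+j\lambda)_++\frac12\right)^2$. The function $\Psi$ is even and convex, and
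$$ \Psi(3)=2591.5,\qquad\Psi(4)=3793.5. $$
For $\lambda\leq3$, the right side of $(\ref{psi})$ is at most $2591.5+18\cdot67=3797.5$. For $3\leq\lambda\leq4$ and $U=12-3\lambda$, the middle expression in $(\ref{psi})$ is convex in $\lambda$. It is at most $3797.5$ at $\lambda=3$, and it equals $3793.5$ at $\lambda=4$. This proves the claim.
\end{proof}

\noindent If $\varphi$ has no ${\rm II}^*$ point, $(\ref{nukappa})$ now gives $\nu\leq267697$.

If $\varphi$ has two ${\rm II}^*$ points, the three quantities attached to $(\ref{two})$ are defined over $\Lee$. Being integral over the invariants, they are regular sections of $-4K_S$, $-6K_S$ and $-12K_S$. Claim \ref{descent} and the estimate used in $(\ref{square})$ give
$$ \nu\ \leq\ \frac{134^2}{264}\,(4.5^2+6.5^2+12.5^2)\ <\ 15000. $$

Suppose finally that $\varphi$ has exactly one ${\rm II}^*$ point. The normalizing coordinate $z$ is unique, so it is defined over $\Lee$. The datum is then given by $(\ref{normal})$, and the $t_w$ are regular on $S$ by integrality. If $S=\Fee_n$ with $n>84$, each $t_w$ vanishes along the negative section to order at least $w(1-2/n)>w-1$. Then $\delta_S\geq1$ on that section, contrary to Claim \ref{base}. So $n\leq84$.

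The group ${\rm Aut}(S)$ acts on $\bigoplus H^0(S,-wK_S)$. The stabilizer of $(t_w)$ preserves the finite measure of Claim \ref{base}. By Poincar\'e recurrence it contains no copy of $\mathbb G_a$ or $\mathbb G_m$, so it is finite. The orbit of $(t_w)$ therefore meets a general affine subspace of codimension $\dim{\rm Aut}(S)$ defined over $\Que$. The coordinates of an intersection point generate a field of definition of the datum. This gives $(\ref{count})$ and completes the proof of Theorem \ref{mainth}. \qed

\section{Consequences of the Bound}\label{conseq}

We first evaluate the right side of $(\ref{count})$. The set $\mathcal W$ has eleven elements, with $\sum w=242$ and $\sum w^2=6644$. For $S=\Pee^2$ one obtains $30990$. For $S=\Fee_n$ one has
$$ h^0(\Fee_n,-wK_{\Fee_n})\ =\ \sum_{j=-w}^w(2w+1+jn)_+,\qquad\dim{\rm Aut}(\Fee_n)\geq n+5. $$
Hence
$$ \nu\ \leq\ 14020+3442\,n+\sum_{w\in\mathcal W}\sum_{j=1}^w(2w+1-jn)_+. $$
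The double sum is at most $13530$ for every $n$, and at most $462$ for $n\geq43$. It follows that $\nu<275000$ for $n\leq75$. For $76\leq n\leq84$ the double sum equals $85-n$, and we obtain
\begin{equation}\label{final}
\nu\ \leq\ 303149-3441\,(84-n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{structure}]
By Proposition \ref{periods}, almost every small deformation of $X$ has a Weierstrass datum with $\nu\geq h^{3,1}(X)+1>275000$. By Theorem \ref{mainth} and the computation above, this datum is given by $(\ref{normal})$ over $\Fee_n$ with $76\leq n\leq84$. Inequality $(\ref{final})$ is the stated bound.

If $h^{3,1}(X)=303148$, then $n=84$. Contract the negative section to obtain $\Pee(1,1,84)$. Each $t_w$ becomes a polynomial of degree $86w$, and $z,x,y$ have degrees $516$, $1204$, $1806$. So $(\ref{normal})$ is a hypersurface $(\ref{max})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
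The inequality follows from Theorem \ref{structure}. The general hypersurface $(\ref{max})$ is simply connected with $H^2(\mathcal O)=0$, and its crepant resolutions have $h^{3,1}=303148$ \cite{cpr}, \cite{klry}. We recall why one of them is smooth, projective and elliptic.

Blow up the locus where the two coordinates of weight one vanish. The ambient space becomes a bundle over $\Pee^1$ with fiber $\Pee(1,42,258,602,903)$. Subdivide the fan of this fiber by star subdivisions at all non-zero lattice points of its reflexive simplex, beginning with the point which resolves the projection to $\Pee(1,42,258)$. These modifications are projective and crepant, and the new fiber has only isolated singularities \cite{batyrev}. They lie over the four coordinate points of weight greater than one. The hypersurface avoids these points, since its equation contains a pure power of each of the four variables. Its strict transform is therefore smooth, by Bertini's theorem, and the resolved projection is an elliptic fibration on it.
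\end{proof}

\noindent We close with a comment on the scope of these results. The bound $\nu\leq303149$ holds for every Weierstrass datum, so it also covers fourfolds whose minimal models are singular. On the other hand, the method says nothing about $h^{1,1}$. In particular, we do not decide whether the Euler number $1820448$ of the resolution of $(\ref{max})$ is the largest possible.

\end{document}
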